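\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\mathrm e}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Sch}{\mathcal S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\erf}{erf}
\allowdisplaybreaks
\title{\textbf{Finite time blow-up and exact lifespan asymptotics for a quadratic Schr\"odinger equation in three dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation
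\[(\partial_t-i\Delta)u=|u|^2\]
on $\R^3$. Small localized solutions are known to exist almost globally, and it has been an open question whether they are global. We prove that every nonzero datum in $L^1\cap L^2$ leads to blow-up in finite time. For data $\ep\phi$ with $\phi$ in the Schwartz class, we show that the solution follows a resonant system on the sphere in logarithmic time, in the spirit of X. Chen's work on the half wave Schr\"odinger equation. We deduce that the lifespan satisfies $\ep^2\log T_\ep\to2\tau_*$, where $\tau_*$ is the blow-up time of the resonant system. For radial $\phi$ the limit is $64/\|\phi\|_{\dot H^{-1/2}}^2$. We also obtain small data blow-up for the nonlinearity $|u|^p$ with $1<p<2$, so that $p=2$ is the critical power in three dimensions.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{nls}
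(\partial_t-i\Delta)u=|u|^2,\qquad u(0)=u_0,\qquad x\in\R^3.
\end{equation}
The equation has no gauge symmetry and does not conserve mass. Its scaling $u\mapsto\lambda^2u(\lambda^2t,\lambda x)$ preserves the $\dot H^{-1/2}$ norm. It is locally well-posed in $L^2$, and we write $T(u_0)\in(0,\infty]$ for the forward lifespan. We ask whether $T(u_0)=\infty$ when $u_0$ is small, smooth and rapidly decaying.

\begin{remark}
Multiplying the unknown by $i\bar\mu$ turns $i\partial_tu+\Delta u=\mu|u|^2$, $\mu\in\mathbb C\setminus\{0\}$, into \eqref{nls}. Moreover $-\bar u(-t)$ solves \eqref{nls} whenever $u$ does. So neither the coupling constant nor the direction of time plays a role.
\end{remark}

\subsection{Earlier results}
\subsubsection{Power nonlinearities}
Equation \eqref{nls} is the case $p=2$ of
\begin{equation}\label{nlsp}
(\partial_t-i\Delta)u=|u|^p,\qquad u(0)=u_0,\qquad x\in\R^3.
\end{equation}
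For $2<p<5$, the dispersive argument of W. Strauss \cite{St} gives global solutions for small localized data. M. Ikeda and Y. Wakasugi \cite{IW} proved small data blow-up for $1<p\le5/3$, under a sign condition on $\int u_0$. M. Ikeda and T. Inui \cite{II} obtained small data blow-up for all $1<p<7/3$, using data bounded below by a multiple of $|x|^{-k}$ at infinity, with $k<2/(p-1)$. For $p>5/3$ they thus rely on slow decay. To our knowledge, the range $5/3<p\le2$ has remained open for integrable data.

\subsubsection{Quadratic nonlinearities}
For the nonlinearities $u^2$ and $\bar u^2$ on $\R^3$, small localized solutions are global. This is due to N. Hayashi and P. Naumkin \cite{HN}, and P. Germain, N. Masmoudi and J. Shatah \cite{GMS} gave a proof by space-time resonances. The nonlinearity $|u|^2$ is not covered by these works. For it, J. Ginibre and N. Hayashi \cite{GH} proved almost global existence. X. Wang \cite{W} gave another proof, pointed out that the interaction of $u$ with $\bar u$ creates a growing mode at low frequency, and proved global existence when the quadratic term carries a small positive number of derivatives.

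\subsubsection{Resonant dynamics in logarithmic time}
Following \cite{KP,HPTV,Xu}, X. Chen \cite{C} studied the equation $(i\partial_t+\mathcal A)U=|U|^2U$ on $\R^2$, with $\mathcal A=\partial_x^2-|D_y|$. In that work the nonlinearity is split into $1/t$ times an autonomous resonant term, plus a remainder whose time integral is controlled. Growth of the resonant system, a cubic Szeg\H o equation, is then passed on to $U$.

\begin{theorem}[\cite{C}]
For every solution $G$ of the non chiral cubic Szeg\H o equation with sufficiently small, regular and localized data, there is a solution $U$ with $\e^{-it\mathcal A}U(t)-G(\pi\log t)\to0$ as $t\to\infty$. For suitable $G$, the norm $\|U(t)\|_{L^2_xH^1_y}$ grows like $\log t$.
\end{theorem}

We do not use this theorem, but we follow its strategy.

\subsection{Main results}
Our first result answers the question above.

\begin{theorem}\label{thm:blow}
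If $u_0\in L^1\cap L^2(\R^3)$ and $u_0\ne0$, then the solution of \eqref{nls} blows up in finite time: $T(u_0)<\infty$, and $\|u(t)\|_{L^2}\to\infty$ as $t\uparrow T(u_0)$.
\end{theorem}

To describe how this happens, we introduce the resonant system. Write $\omega=x/|x|$, and let the Fourier transform be unitary. For $\gamma\in C^\infty(\Sp)$, define $\K\gamma\in C^\infty(\Sp)$ by
\[
\mathcal F\big(|x|^{-2}\gamma(\omega)\big)(\xi)=|\xi|^{-1}\,\K\gamma(\xi/|\xi|).
\]
Given $\phi\in\Sch(\R^3)\setminus\{0\}$, consider
\begin{equation}\label{res}
\partial_\tau\Gamma=\tfrac12|\K\Gamma|^2,\qquad
\Gamma(0,\omega)=\Gamma_0(\omega):=\tfrac12\int_0^\infty|\widehat\phi(r\omega)|^2\,r\,dr .
\end{equation}
By Proposition \ref{prop:res}, this system has a unique smooth solution on a bounded maximal interval $[0,\tau_*)$. Put $T_\ep=T(\ep\phi)$. The next theorem says that the profile $\e^{-it\Delta}u(t)$ develops the tail $\ep^2|x|^{-2}\Gamma(\ep^2\log|x|,\omega)$ up to $|x|\sim\sqrt t$.

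\begin{theorem}\label{thm:dyn}
Let $0<\tau_1<\tau_*$ and $t_1=\e^{2\tau_1/\ep^2}$. For small $\ep>0$ we have $T_\ep>t_1$, and the solution with datum $\ep\phi$ satisfies
\[
\left|\int_{\R^3}\Big[\frac{\lambda^2}{\ep^2}\big(\e^{-it\Delta}u(t)\big)(\lambda x)-\frac{\Gamma(\ep^2\log\lambda,\omega)}{|x|^2}\Big]\overline{h(x)}\,dx\right|\lesssim\ep ,
\]
uniformly for $\ep^{-8}\le\lambda\le\sqrt t\le\sqrt{t_1}$ and for $h$ in a bounded subset of $\Sch(\R^3)$.
\end{theorem}

The blow-up of the resonant system is inherited by the equation.

\begin{theorem}\label{thm:life}
For every $\phi\in\Sch(\R^3)\setminus\{0\}$,
\[
\lim_{\ep\to0^+}\ep^2\log T_\ep=2\tau_*\le\frac{64}{\|\phi\|_{\dot H^{-1/2}}^2}.
\]
Equality holds when $\phi$ is radial.
\end{theorem}

Below the quadratic power we have the following result.

\begin{theorem}\label{thm:p}
Let $1<p<2$ and $u_0\in L^1\cap L^2(\R^3)$, with $u_0\neq0$ and $\re\int u_0\ge0$. Then the solution of \eqref{nlsp} blows up in finite time.
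\end{theorem}

\begin{remark}
Together with \cite{St}, Theorems \ref{thm:blow} and \ref{thm:p} show that $p=2$ is the critical power for \eqref{nlsp} with Schwartz data, and that it belongs to the blow-up range. Theorem \ref{thm:life} is an analogue of the lifespan formula of F. John \cite{J} and L. H\"ormander \cite{H} for quasilinear waves. We do not describe the shape of the singularity.
\end{remark}

Here is the mechanism. A free wave with profile $f$ has density close to $(2t)^{-3}|\widehat f(x/2t)|^2$. Integrated in time, this source adds to the profile a tail of size $|x|^{-2}$. If $f=|x|^{-2}\gamma(\omega)$, the density is $(2t)^{-1}|x|^{-2}|\K\gamma|^2$, which has the same homogeneity in $x$ and the factor $1/t$. This is the resonant term in \eqref{res}.

There are two main differences from \cite{C}. First, the resonant dynamics takes place at very low frequency, so its clock depends on the spatial scale as well as on $t$. We handle this in weak $L^3$; weak Lebesgue spaces were used for Schr\"odinger equations in \cite{CVV}. Second, the resonant system blows up, and the last stage is not perturbative. For that stage we construct a superposition of Gaussian waves with positive real part, and combine it with the test function method of \cite{Z,IW}. The use of positive linear solutions to gain a logarithm at a critical power comes from the work of B. Yordanov and Q. Zhang \cite{YZ} and Y. Zhou \cite{Zh} on wave equations.

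\subsection{Plan of the paper}
Section 2 collects notation and linear estimates. Section 3 extracts the resonant part of the nonlinearity, and Section 4 studies \eqref{res}. The theorems are proved in Section 5, where the proofs of Theorems \ref{thm:blow} and \ref{thm:p} do not depend on Sections 3 and 4. The Appendix contains the Duhamel estimates in weak Lebesgue spaces.

\section{Preliminaries}
\subsection{Notation}
We write $\jb x=(1+|x|^2)^{1/2}$, $(f,g)=\int f\bar g$, $\widehat f(\xi)=(2\pi)^{-3/2}\int\e^{-ix\cdot\xi}f\,dx$, and
\[
S(t)=\e^{it\Delta},\qquad D_tf(x)=(2it)^{-3/2}\e^{i|x|^2/4t}\widehat f(x/2t).
\]
For $g\in\Sch$ and $\lambda>0$, let $g_\lambda(t)=S(t)[g(\cdot/\lambda)]$.

\begin{lemma}\label{lem:free}
For every $n$, uniformly for $g$ in a bounded subset of $\Sch$,
\begin{align}
|g_\lambda(t,x)|&\lesssim(1+t/\lambda^2)^{-3/2}\jb{x/(\lambda+t/\lambda)}^{-n},&&t\ge0,\label{fa}\\
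|g_\lambda(t,x)-D_t[g(\cdot/\lambda)](x)|&\lesssim(\lambda^2/t)^{5/2}\jb{\lambda x/t}^{-n},&&t\ge\lambda^2,\label{fb}\\
|g_\lambda(t,x)-g(x/\lambda)|&\lesssim t\lambda^{-2}\jb{x/\lambda}^{-n},&&0\le t\le\lambda^2.\label{fc}
\end{align}
\end{lemma}
\begin{proof}
By scaling, take $\lambda=1$. For $t\le1$, the functions $S(t)g$ and $t^{-1}(S(t)-1)g$ are bounded in $\Sch$. For $t\ge1$ we have $S(t)g=D_t(\e^{i|y|^2/4t}g)$, and both $\e^{i|y|^2/4t}g$ and $t(\e^{i|y|^2/4t}-1)g$ are bounded in $\Sch$.
\end{proof}

\subsection{The integral equation}
Let $\I F(t)=\int_0^tS(t-s)F(s)\,ds$. We use the Strichartz estimate \cite{KT}
\begin{equation}\label{str}
\|S(t)f+\I F\|_{L^\infty_tL^2_x\cap L^2_tL^6_x}\lesssim\|f\|_{L^2}+\|F\|_{L^1_tL^2_x+L^{4/3}_tL^{3/2}_x+L^{8/5}_tL^{4/3}_x}
\end{equation}
and the standard local theory \cite{T,Caz}. For $1<p\le2$ and $u_0\in L^2$, the equation $u=S(t)u_0+\I(|u|^p)$ has a unique maximal solution $u\in C([0,T);L^2)$ with locally finite Strichartz norms. If $T<\infty$, then $\|u(t)\|_{L^2}\to\infty$ as $t\uparrow T$. If $u_0\in H^1$, then $u\in C([0,T);H^1)$. For $g\in\Sch$, the integral equation gives
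\begin{equation}\label{pair}
(u(t),g_\lambda(t))=(u_0,g_\lambda(0))+\int_0^t\!\!\int|u|^p\,\overline{g_\lambda}\,dx\,ds .
\end{equation}

\subsection{Function spaces}
Let $\|\cdot\|_{q,\infty}$ be a norm on the weak space $L^{q,\infty}(\R^3)$, $1<q<\infty$. We use H\"older's inequality in these spaces and their duality with $L^{q',1}$. Set $\kappa_q=3/q-1$. By real interpolation,
\begin{equation}\label{disp}
\|S(t)f\|_{q,\infty}\lesssim t^{-1/2+\kappa_q}\|f\|_{q',\infty},\qquad 2<q<\infty .
\end{equation}
Note that $\kappa_3=0$, $\kappa_{12/5}=1/4$ and $\kappa_4=-1/4$. On a time interval starting at $0$, define
\[
\|z\|_X=\sup_t\jb t^{1/2}\|z(t)\|_{3,\infty},\qquad
\|w\|_Y=\max_{q\in\{12/5,\,4\}}\sup_t\jb t^{1/2-\kappa_q}\|w(t)\|_{q,\infty}.
\]
Then $\|w\|_X\lesssim\|w\|_Y$. For $\theta\in\{1/2,1\}$ and $\ell=\jb t^\theta$, put
\[
\Theta_\theta(t,x)=\jb t^{-1}\ell^{-1}|x|^{-1}\jb{x/\ell}^{-2}.
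\]
A general source of critical size costs a logarithm, while a source concentrated at one moving scale does not. This is the content of the next lemma, proved in the Appendix. Its constants do not depend on the time interval.

\begin{lemma}\label{lem:duh}
\emph{(i)} If $\|F(s)\|_{3/2,\infty}\le\jb s^{-1}y(s)$ with $y$ nondecreasing, then
\[
\jb t^{1/2}\|\I F(t)\|_{3,\infty}\lesssim y(t)+\int_0^t\frac{y(s)}{\jb s}\,ds .
\]
\emph{(ii)} If $|F|\le\Theta_\theta$, then $\|\I F\|_X\lesssim1$.

\noindent\emph{(iii)} If $|F|\le|w||z|$, then $\|\I F\|_X\lesssim\|w\|_Y\|z\|_X$.
\end{lemma}

\section{Decomposition of the nonlinearity}
In this section $\phi$ and $\tau_1<\tau_*$ are fixed, $\ep$ is small, and $0\le t\le t_1=\e^{2\tau_1/\ep^2}$. Constants may depend on $\phi$ and $\tau_1$. By Proposition \ref{prop:res}, $\Gamma$ is smooth on $[0,\tau_1]\times\Sp$.

Let $\chi$ be a smooth radial function with $\chi=0$ for $|x|\le1/2$ and $\chi=1$ for $|x|\ge1$. Define
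\[
\Lambda=\frac{t|x|}{t+|x|^2},\qquad\vartheta(t,x)=\log\jb\Lambda,\qquad
G(t,x)=\ep^2\,\frac{\chi(x)}{|x|^2}\,\Gamma\big(\ep^2\vartheta(t,x),\omega\big).
\]
Since $\Lambda\le\sqrt t/2$, we have $0\le\ep^2\vartheta\le\tau_1$. Direct computation gives $|x\cdot\nabla\vartheta|\le1$ and
\begin{equation}\label{dth}
\partial_t\vartheta=\frac{\Lambda^2}{1+\Lambda^2}\,\frac{|x|^2}{t(t+|x|^2)} .
\end{equation}
For $j\ge1$, $(x\cdot\nabla)^j\vartheta=O(1)$ and $(x\cdot\nabla)^j\partial_t\vartheta=O(\partial_t\vartheta)$. Hence
\begin{equation}\label{symb}
|\partial_x^\alpha G|\lesssim\ep^2\jb x^{-2-|\alpha|},\qquad
|\partial_x^\alpha\partial_tG|\lesssim\ep^4\,\frac{\min(1,t^2\jb x^{-2})}{t(t+\jb x^2)}\,\jb x^{-|\alpha|}.
\end{equation}
If $1\le\lambda\le2\sqrt t$, then $\lambda/5\le\Lambda\le\lambda$ on the sphere of radius $\lambda$, and therefore
\begin{equation}\label{slow}
|\vartheta(t,y)-\log\lambda|\lesssim1+\big|\log(|y|/\lambda)\big|\qquad\text{for all }y\ne0 .
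\end{equation}
The approximate solution will be $u_1+u_2+v$, where
\[
u_1=\ep S(t)\phi,\qquad u_2=\I(|u_1|^2)-S(t)G(0),\qquad v=S(t)G(t).
\]

\begin{proposition}\label{prop:dec}
On $[0,t_1]$ we have $\|u_1\|_Y\lesssim\ep$, $\|u_2\|_Y\lesssim\ep^2$ and $\|v\|_X\lesssim\ep^2$. Moreover,
\[
|v|^2=S(t)\partial_tG+\mathcal E,\qquad\text{with}\quad\|\I\mathcal E\|_X\lesssim\ep^4 .
\]
\end{proposition}

\subsection{The first interaction}
\begin{lemma}\label{lem:u2}
We have $\|u_1\|_Y\lesssim\ep$ and $\|u_2\|_Y\lesssim\ep^2$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{fa}. Let $W(s,x)=\mathbf 1_{s\ge1}(2s)^{-3}|\widehat\phi(x/2s)|^2$ and $E(s)=|S(s)\phi|^2-S(s)W(s)$. Then
\[
\ep^{-2}u_2=\I E+S(t)\Big[\int_0^\infty W\,ds-\ep^{-2}G(0)\Big]-\int_t^\infty S(t)W(s)\,ds .
\]
Let $q\in\{12/5,4\}$. Apply \eqref{fa} and \eqref{fb} to $\phi$, and \eqref{fc} to $W(s)$ with $\lambda=s$. This gives $|E|\lesssim\jb s^{-4}\jb{x/\jb s}^{-4}$, so $\|E(s)\|_{L^{q'}}\lesssim\jb s^{-7/4}$. By \eqref{disp}, $\|\I E\|_Y\lesssim1$.

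The function $\int_0^\infty W\,ds$ is smooth. The substitution $r=|x|/2s$ shows that it equals
\[
\frac1{2|x|^2}\int_0^{|x|/2}|\widehat\phi(r\omega)|^2r\,dr .
\]
By the definition of $\Gamma_0$, the bracket above is a fixed Schwartz function. Finally, \eqref{fa} gives $\|S(t)W(s)\|_{L^q}\lesssim s^{-2+\kappa_q}$ for $s\ge\max(t,1)$. So the last term is $O(\jb t^{-1+\kappa_q})$ in $L^q$.
\end{proof}

\subsection{The evolution of the tail}
\begin{lemma}\label{lem:tail}
Let $1\le t\le t_1$.

\noindent\emph{(a)} $|v|\lesssim\ep^2/t$ for $|x|\le\sqrt t$, and $|v-D_tG(t)|\lesssim\ep^2|x|^{-2}$ for $|x|\ge\sqrt t$.

\noindent\emph{(b)} $|\widehat G(t,\xi)|\lesssim\ep^2|\xi|^{-1}\jb\xi^{-2}$. If $\sqrt t\le|x|\le t$, $\xi=x/2t$ and $\tau=\ep^2\vartheta(t,x)$, then
\[
\widehat G(t,\xi)=\ep^2|\xi|^{-1}\K\Gamma(\tau)(\omega)+O\big(\ep^2+\ep^4|\xi|^{-1}\big).
\]
\emph{(c)} $|(S(t)-1)\partial_tG|\lesssim\ep^4t^{-2}\jb{x/\sqrt t}^{-3}$.
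\end{lemma}
\begin{proof}
Use a smooth dyadic partition to write $G=\sum_\lambda G^\lambda$, $\lambda=1,2,4,\dots$, with $G^\lambda$ supported in $|x|\sim\lambda$. By \eqref{symb}, the functions $\ep^{-2}\lambda^2G^\lambda(\lambda\,\cdot)$ are bounded in $\Sch$. In particular,
\begin{equation}\label{Ghat}
|\widehat{G^\lambda}(\xi)|\lesssim\ep^2\lambda\jb{\lambda\xi}^{-4}.
\end{equation}

(a) By \eqref{fa}, $|S(t)G^\lambda|\lesssim\ep^2\min(\lambda t^{-3/2},\lambda^{-2})$, which sums to $O(\ep^2/t)$. Now let $|x|\ge\sqrt t$. Use \eqref{fb} for $\lambda\le\sqrt t$, and \eqref{fa} and \eqref{Ghat} for $\lambda>\sqrt t$. Then $\ep^{-2}|v-D_tG|$ is bounded by a constant times
\[
\sum_{\lambda\le\sqrt t}\frac{\lambda^3}{t^{5/2}}\jb{\lambda x/t}^{-4}
+\sum_{\lambda>\sqrt t}\Big(\lambda^{-2}\jb{x/\lambda}^{-4}+\frac{\lambda}{t^{3/2}}\jb{\lambda x/t}^{-4}\Big)
\lesssim\frac{t^{1/2}}{|x|^3}+\frac1{|x|^2}+\frac t{|x|^4}\lesssim\frac1{|x|^2}.
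\]

(b) The first bound is the sum of \eqref{Ghat}. For the second, note that $|\xi|^{-1}\in[2,2\sqrt t]$ and $\vartheta(t,x)=\log|\xi|^{-1}+O(1)$. Write
\[
G(t,y)-\frac{\ep^2}{|y|^2}\Gamma\Big(\tau,\frac y{|y|}\Big)=\ep^2\,\frac{\chi(y)-1}{|y|^2}\,\Gamma\Big(\tau,\frac y{|y|}\Big)+P(y).
\]
The first term on the right is $O(\ep^2)$ in $L^1$. The second is supported in $|y|\ge1/2$, and by \eqref{slow} it satisfies
\[
|\partial^\alpha P|\lesssim\ep^4\big(1+|\log(|y||\xi|)|\big)|y|^{-2-|\alpha|}.
\]
A dyadic decomposition of $P$ gives $|\widehat P(\xi)|\lesssim\ep^4\sum_\lambda(1+|\log(\lambda|\xi|)|)\lambda\jb{\lambda\xi}^{-4}\lesssim\ep^4|\xi|^{-1}$.

(c) By \eqref{symb}, $\partial_tG^\lambda$ is a bump at scale $\lambda$ of size $\ep^4t^{-1}(t+\lambda^2)^{-1}$. The sum of the pieces with $\lambda\le\sqrt t$ is $O(\ep^4t^{-2})$ and is supported in $|x|\lesssim\sqrt t$. By \eqref{fa}, its image under $S(t)$ is bounded by a constant times
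\[
\ep^4t^{-2}\sum_{\lambda\le\sqrt t}(\lambda^2/t)^{3/2}\jb{\lambda x/t}^{-4}\lesssim\ep^4t^{-2}\jb{x/\sqrt t}^{-3}.
\]
By \eqref{fc}, the other pieces contribute $O\big(\ep^4\sum_{\lambda>\sqrt t}\lambda^{-4}\jb{x/\lambda}^{-5}\big)=O\big(\ep^4(t+|x|^2)^{-2}\big)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dec}}
For $t\le1$, a dyadic decomposition with \eqref{fa} and \eqref{symb} gives $|v|\lesssim\ep^2\jb x^{-2}$ and $|S(t)\partial_tG|\lesssim\ep^4\jb x^{-4}$. For $t\ge1$, \eqref{disp} gives $\|v\|_{3,\infty}\lesssim\ep^2t^{-1/2}$. Thus $\|v\|_X\lesssim\ep^2$. We claim that
\begin{equation}\label{Ebound}
|\mathcal E|\lesssim\ep^4(\Theta_{1/2}+\Theta_1)+\ep^6\jb t^{-1}|x|^{-2}.
\end{equation}
For $t\le1$ this follows from the bounds just given. For $t\ge1$, by Lemma \ref{lem:tail}(c), it is enough to prove the same bound for $|v|^2-\partial_tG$.

If $|x|\le\sqrt t$, both terms are $O(\ep^4t^{-2})$. If $|x|\ge t$, both are $O(\ep^4t|x|^{-4})$. In these two regions \eqref{Ebound} follows. If $\sqrt t\le|x|\le t$, put $\tau=\ep^2\vartheta(t,x)$. Lemma \ref{lem:tail}(a), (b) and \eqref{dth} give
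\begin{align*}
|v|^2&=\frac{\ep^4}{t|x|^2}\cdot\frac12|\K\Gamma(\tau)(\omega)|^2
+O\Big(\frac{\ep^4}{t^{1/2}|x|^3}+\frac{\ep^4}{t^2|x|}+\frac{\ep^6}{t|x|^2}\Big),\\
\partial_tG&=\frac{\ep^4}{t|x|^2}\,\partial_\tau\Gamma(\tau,\omega)+O\Big(\frac{\ep^4}{|x|^4}+\frac{\ep^4}{t^3}\Big).
\end{align*}
The leading terms agree by \eqref{res}, and \eqref{Ebound} is proved.

Split $\mathcal E$ into three pieces according to \eqref{Ebound}. Lemma \ref{lem:duh}(i) and (ii) yield $\|\I\mathcal E\|_X\lesssim\ep^4+\ep^6\log t_1\lesssim\ep^4$. The remaining bounds are Lemma \ref{lem:u2}. \qed

\section{The resonant system}
\subsection{Reduction to a Riccati equation}
Polar coordinates and the identity $\int_0^\infty\e^{-irs}dr=\pi\delta(s)-i\,\mathrm{p.v.}\frac1s$ give
\[
\K=\sqrt{\pi/2}\,(\M-i\mathcal H),\qquad
\mathcal H\gamma(\omega)=\frac1{2\pi^2}\,\mathrm{p.v.}\!\int_{\Sp}\frac{\gamma(\omega')}{\omega\cdot\omega'}\,d\omega' .
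\]
Here $\M\gamma(\omega)$ is the mean of $\gamma$ over the great circle $\omega^\perp$, that is, the Funk transform. The operator $\M$ commutes with rotations and preserves positivity and means. The function $\M\gamma$ is even, $\mathcal H\gamma$ is odd, and $\mathcal H$ vanishes on even functions.

\begin{proposition}\label{prop:res}
The system \eqref{res} has a unique maximal smooth solution. Its lifespan satisfies $0<\tau_*\le32/\|\phi\|^2_{\dot H^{-1/2}}$, with equality if $\phi$ is radial.
\end{proposition}
\begin{proof}
The function $\Gamma$ is real, so $\partial_\tau\Gamma=\frac\pi4\big((\M\Gamma)^2+(\mathcal H\Gamma)^2\big)$ is even. Hence $\mathcal H\Gamma$ stays equal to $H_0:=\mathcal H\Gamma_0$, and \eqref{res} is equivalent to
\begin{equation}\label{ric}
\partial_\tau\Gamma=\tfrac\pi4\big((\M\Gamma)^2+H_0^2\big).
\end{equation}
This is an ordinary differential equation in $C^k(\Sp)$ for every $k$. The derivatives of $\Gamma$ along rotation fields solve linear equations, so the solution remains smooth as long as it remains bounded.

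The mean $m$ of $\Gamma$ satisfies $m(0)=\frac1{8\pi}\|\phi\|_{\dot H^{-1/2}}^2$ and, by Jensen's inequality, $m'\ge\frac\pi4m^2$. Thus $\tau_*\le4/(\pi m(0))$. For radial $\phi$ we have $H_0=0$, $\Gamma=m$ and $m'=\frac\pi4m^2$.
\end{proof}

\subsection{Behaviour at the blow-up time}
To transfer blow-up to \eqref{nls}, we need to know that it is visible in an integral norm. The comparison of angular and time derivatives used below is of the type used in \cite{CF} for nonlinear waves.

\begin{proposition}\label{prop:div}
We have $\inf_{\tau<\tau_*}\|\K\Gamma(\tau)\|_{L^2(\Sp)}>0$ and $\int_0^{\tau_*}\|\K\Gamma\|_{L^2(\Sp)}^2\,d\tau=\infty$.
\end{proposition}
\begin{proof}
Let $\beta=\M\Gamma$. It is nonnegative and nondecreasing in $\tau$, it satisfies $|\K\Gamma|\ge\beta$, and
\begin{equation}\label{beta}
b:=\partial_\tau\beta=\tfrac\pi4\M(\beta^2+H_0^2).
\end{equation}
Choose $\omega_0$ with $\Gamma_0(\omega_0)>0$. Then $\beta(0)>0$ on $\omega_0^\perp$, which gives the first assertion. Every great circle meets $\omega_0^\perp$, so $b(\tau)\ge b(0)\ge c_0>0$ on $\Sp$.

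Let $\Omega$ be one of the three rotation fields, and put $j_\pm=C(1+\tau)b\pm\Omega\beta$. Then
\[
\partial_\tau j_\pm=\tfrac\pi2\M(\beta j_\pm)+Cb\pm\tfrac\pi2\M(H_0\,\Omega H_0).
\]
For large $C$, both $j_\pm(0)$ and the sum of the last two terms are nonnegative. Picard iteration then gives $j_\pm\ge0$. Therefore $|\nabla\beta|\lesssim\partial_\tau\beta$ on $[0,\tau_*)$. The trace inequality from $W^{1,1}(\Sp)$ to great circles yields
\[
\|\M(\beta^2)\|_{L^\infty}\lesssim\|\beta^2\|_{W^{1,1}}\lesssim\|\beta\|_{L^2}^2+\frac d{d\tau}\|\beta\|_{L^2}^2 .
\]
Integrating \eqref{beta} and using monotonicity, we find $\|\beta(\tau)\|_{L^\infty}\lesssim1+\|\beta(\tau)\|_{L^2}^2$.

If the integral in the statement were finite, then $\|\beta\|_{L^\infty}$ would be integrable on $[0,\tau_*)$. Gronwall's inequality in \eqref{beta} would bound $\beta$, and \eqref{ric} would bound $\Gamma$. This contradicts the maximality of $\tau_*$.
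\end{proof}

\section{Proofs of the main results}
\subsection{Resonant dynamics}
\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Put $w=u_1+u_2$ and $z=u-w-v$. Since $v=S(t)G(0)+\I[S(s)\partial_sG]$, we have
\[
z=\I\Big[\mathcal E+2\re(u_1\bar u_2)+|u_2|^2+2\re\big(w\,\overline{(v+z)}\big)+2\re(v\bar z)+|z|^2\Big].
\]
For $t<\min(T_\ep,t_1)$, let $y(t)$ be the $X$ norm of $z$ on $[0,t]$. It is continuous, because $z$ is continuous with values in $H^1$, and $y(0)=0$. Use Proposition \ref{prop:dec} for the first term, Lemma \ref{lem:duh}(iii) for the next three, and Lemma \ref{lem:duh}(i) for the last two. As long as $y\le\ep^2$, we obtain
\[
y(t)\lesssim\ep^3+\ep\,y(t)+\ep^2\int_0^t\frac{y(s)}{\jb s}\,ds .
\]
Since $\ep^2\log t_1=2\tau_1$, Gronwall's inequality gives $y\lesssim\ep^3$. For small $\ep$, a continuity argument extends this bound to all $t<\min(T_\ep,t_1)$.

If $T_\ep\le t_1$, then $|u|^2$ is bounded in $L^{3/2,\infty}\subset L^{4/3}+L^2$ on $[0,T_\ep)$. By \eqref{str}, $u$ is bounded in $L^2$ on this interval, which is impossible. Hence $T_\ep>t_1$.

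The first integral in the theorem is $\ep^{-2}\lambda^{-1}(u(t),h_\lambda(t))$. For $t\ge\lambda^2$, \eqref{fa} gives
\[
\|h_\lambda(t)\|_{L^{3/2,1}}\lesssim\lambda t^{1/2},\qquad\|h_\lambda(t)\|_{L^{4/3,1}}\lesssim\lambda^{3/4}t^{3/4}.
\]
So $z$ contributes $O(\ep)$, and $w$ contributes $O(\ep^{-1}\lambda^{-1/4})=O(\ep)$. The contribution of $v$ is
\[
\int\frac{\chi(\lambda x)}{|x|^2}\,\Gamma\big(\ep^2\vartheta(t,\lambda x),\omega\big)\,\bar h\,dx
=\int\frac{\Gamma(\ep^2\log\lambda,\omega)}{|x|^2}\,\bar h\,dx+O(\ep^2+\lambda^{-1}),
\]
by \eqref{slow}.
\end{proof}

\subsection{Blow-up}
In this subsection $u$ is the maximal solution of \eqref{nlsp} on $[0,T)$, with $1<p\le2$ and $u_0\in L^1\cap L^2$. Constants depend only on $p$. For $R^2<T$, define
\begin{equation}\label{A}
N_R(t)=\int|u(t)|^p\jb{x/R}^{-4}dx,\qquad
A(R)=\frac1R\int_0^{R^2}N_R(t)\,dt=\int_0^RN_R(\lambda R)\,d\lambda .
\end{equation}
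The function $A$ is continuous. We begin with the usual test function bound.

\begin{lemma}\label{lem:apriori}
If $2R^2<T$, then $A(R)\lesssim\|u_0\|_{L^1}/R+R^{4-2p'}$.
\end{lemma}
\begin{proof}
Let $\Psi=\eta(t/R^2)^{p'}\jb{x/R}^{-4}$, where $\eta$ is smooth, $0\le\eta\le1$, $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Then $|\partial_t\Psi|+|\Delta\Psi|\lesssim R^{-2}\eta^{p'-1}\jb{x/R}^{-4}$. Testing the equation against $\Psi$ and using H\"older's inequality gives
\[
\iint|u|^p\Psi\le\|u_0\|_{L^1}+CR^{5/p'-2}\Big(\iint|u|^p\Psi\Big)^{1/p}.
\]
Young's inequality concludes the proof.
\end{proof}

From now on $g(x)=\e^{-|x|^2/4}$, so that
\[
g_\lambda(t,x)=\lambda^3(\lambda^2+it)^{-3/2}\exp\Big(-\frac{|x|^2}{4(\lambda^2+it)}\Big).
\]
Each of these waves oscillates, but a suitable superposition is essentially positive.

\begin{lemma}\label{lem:pos}
For $0<\rho<R$ and $0\le t\le R^2$, let $k(t,x)=\int_{\max(\rho,t/R)}^Rg_\lambda(t,x)\lambda^{-2}d\lambda$. Then
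\[
\re k(t,x)\ge\frac{c\,\mathbf 1_{|x|\le R}}{\rho+|x|+\sqrt t}-\frac CR\jb{x/R}^{-4}.
\]
\end{lemma}
\begin{proof}
For $a>0$, the substitution $\nu=(\lambda^2+it)^{-1/2}$ gives
\[
\psi_a:=\int_a^\infty g_\lambda\,\frac{d\lambda}{\lambda^2}=\int_0^{(a^2+it)^{-1/2}}\e^{-|x|^2\nu^2/4}d\nu=\frac{\sqrt\pi}{|x|}\erf\zeta,
\qquad\zeta=\frac{|x|}{2(a^2+it)^{1/2}} .
\]
Integrating along a segment shows that $|\psi_a|\le1/a$. Since $|\arg\zeta|\le\pi/4$,
\[
|1-\erf\zeta|=\frac2{\sqrt\pi}\Big|\e^{-\zeta^2}\int_0^\infty\e^{-s^2-2s\zeta}ds\Big|
\le\frac2{\sqrt\pi}\int_0^\infty\e^{-s^2-\sqrt2s|\zeta|}ds\le1-c\min(1,|\zeta|).
\]
Therefore $\re\psi_a\gtrsim(a+|x|+\sqrt t)^{-1}$. We have $k=\psi_a-\psi_R$ with $a=\max(\rho,t/R)\le\rho+\sqrt t$, which proves the lemma for $|x|\le R$. For $|x|>R$, \eqref{fa} with $n=4$ gives
\[
|k|\lesssim|x|^{-4}\int_{t/R}^R(\lambda^2+t^{5/2}\lambda^{-3})\,d\lambda\lesssim R^3|x|^{-4}.\qedhere
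\]
\end{proof}

\begin{lemma}\label{lem:key}
If $0<\rho<R$ and $R^2<T$, then
\begin{multline}\label{key}
c\int_0^{R^2}\!\!\int_{|x|\le R}\frac{|u|^p\,dx\,dt}{\rho+|x|+\sqrt t}+\re\int_\rho^R(u_0,g_\lambda(0))\frac{d\lambda}{\lambda^2}\\
\le CA(R)+CR^{3/p'-3/2}A(R)^{1/p}\Big(\int_\rho^R\lambda^{-p'/2}d\lambda\Big)^{1/p'}.
\end{multline}
\end{lemma}
\begin{proof}
We observe the wave $g_\lambda$ at time $\lambda R$, when it has spread to radius $R$. Set
\[
I=\int_\rho^R\big(u(\lambda R),g_\lambda(\lambda R)\big)\frac{d\lambda}{\lambda^2}.
\]
By \eqref{pair} and Fubini's theorem,
\[
I=\int_\rho^R(u_0,g_\lambda(0))\frac{d\lambda}{\lambda^2}+\int_0^{R^2}\!\!\int|u|^p\,\bar k\,dx\,dt .
\]
By Lemma \ref{lem:pos}, the left side of \eqref{key} is at most $|I|+CA(R)$. Next, \eqref{fa} gives $|g_\lambda(\lambda R)|\lesssim(\lambda/R)^{3/2}\jb{x/R}^{-4}$ for $\lambda\le R$. H\"older's inequality in $x$ yields
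\[
|I|\lesssim R^{3/p'-3/2}\int_\rho^R\lambda^{-1/2}N_R(\lambda R)^{1/p}d\lambda .
\]
We conclude by H\"older's inequality in $\lambda$ and \eqref{A}.
\end{proof}

For $p=2$, this becomes a Riccati inequality in the logarithm of the scale.

\begin{proposition}\label{prop:crit}
Let $p=2$. There is an absolute constant $C_*$ such that
\[
\int_\rho^RA(\lambda)\frac{d\lambda}\lambda\le C_*\qquad\text{whenever}\quad\|u_0\|_{L^1}\le\rho<R\quad\text{and}\quad2R^4/\rho^2<T .
\]
\end{proposition}
\begin{proof}
Let $\sigma_1=\log(R/\rho)$. For $0<\sigma\le2\sigma_1$, put $L=\rho\e^\sigma$ and $B(\sigma)=\int_\rho^LA(\lambda)\,d\lambda/\lambda$. Then $2L^2<T$, so $B'(\sigma)=A(L)\lesssim1$ by Lemma \ref{lem:apriori}. Also,
\[
B(\sigma)=\int_0^{L^2}\!\!\int|u|^2\Big(\int_{\max(\rho,\sqrt t)}^L\jb{x/\lambda}^{-4}\frac{d\lambda}{\lambda^2}\Big)dx\,dt .
\]
The inner integral is $O\big((\rho+|x|+\sqrt t)^{-1}\big)$, and it is $O(L^3|x|^{-4})$ for $|x|>L$. Apply \eqref{key} with $L$ in place of $R$. The term containing $u_0$ is at most $\|u_0\|_{L^1}/\rho\le1$ in modulus. We obtain
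\[
B(\sigma)\le C_1\big(1+(\sigma B'(\sigma))^{1/2}\big).
\]
If $B(\sigma_1)\ge2C_1$, then $B'\ge B^2/(4C_1^2\sigma)$ on $[\sigma_1,2\sigma_1]$. Integrating gives $1/B(\sigma_1)\ge\log2/(4C_1^2)$. So we may take $C_*=\max(2C_1,4C_1^2/\log2)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:blow} and \ref{thm:p}]
Suppose that $T=\infty$. There is a sequence $R_n\to\infty$ along which the right side of \eqref{key} tends to $0$ for every fixed $\rho$. For $p<2$ this follows from Lemma \ref{lem:apriori}, since $p'>2$. For $p=2$, Proposition \ref{prop:crit} gives $\int^\infty A\,d\lambda/\lambda<\infty$, so we can choose $R_n$ with $A(R_n)\log R_n\to0$. Passing to the limit and multiplying by $\rho$, we get
\[
c\int_0^\infty\!\!\int\frac{\rho\,|u|^p\,dx\,dt}{\rho+|x|+\sqrt t}\le-\re\ \rho\int_\rho^\infty(u_0,g_\lambda(0))\frac{d\lambda}{\lambda^2}.
\]
Now $(u_0,g_\lambda(0))\to\int u_0$ as $\lambda\to\infty$. Letting $\rho\to\infty$ gives
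\[
c\int_0^\infty\!\!\int|u|^p\,dx\,dt\le-\re\int u_0 .
\]
If $\re\int u_0\ge0$, this forces $u=0$. Theorem \ref{thm:p} is proved.

For $p=2$ and general $u_0$, we have shown that $K=\|u\|_{L^2((0,\infty)\times\R^3)}$ is finite. Hence $\|u(s_n)\|_{L^2}\to0$ along some sequence $s_n\to\infty$. Let $Z(s)$ be the norm of $u$ in $L^\infty_tL^2_x\cap L^2_tL^6_x$ on $[s,s_n]$. On this interval,
\[
\||u|^2\|_{L^{4/3}_tL^{3/2}_x}\le\|u\|_{L^4_tL^2_x}\|u\|_{L^2_tL^6_x}\le K^{1/2}Z(s)^{3/2}.
\]
Applying \eqref{str} backward from $s_n$ gives $Z(s)\le C\|u(s_n)\|_{L^2}+CK^{1/2}Z(s)^{3/2}$. For large $n$, continuity in $s$ yields $\|u_0\|_{L^2}\le Z(0)\le2C\|u(s_n)\|_{L^2}$. Thus $u_0=0$, which proves Theorem \ref{thm:blow}.
\end{proof}

\subsection{The lifespan}
\begin{proof}[Proof of Theorem \ref{thm:life}]
Theorem \ref{thm:dyn} gives $\liminf\ep^2\log T_\ep\ge2\tau_*$, and Proposition \ref{prop:res} gives the bound on $\tau_*$. It remains to estimate $T_\ep$ from above. The idea is that the waves emitted during the resonant stage keep $A(R)$ large at all later scales.

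Fix $0<\tau_0<\tau_1<\tau_*$, and put $t_1=\e^{2\tau_1/\ep^2}$ and $J=\int_0^{\tau_0}\|\K\Gamma\|_{L^2}^2\,d\tau$. We claim that there is an absolute constant $c_1>0$ such that, for small $\ep$,
\begin{equation}\label{persist}
A(R)\ge c_1\ep^2J\qquad\text{whenever}\quad R\ge\sqrt{t_1}\quad\text{and}\quad2R^2<T_\ep .
\end{equation}
Fix once and for all $\varphi\in C_c^\infty((1,2))$ with $\int\varphi(r)r\,dr=1$ and $\varphi\ge0$. For $\ep^{-8}\le\lambda\le\e^{\tau_0/\ep^2}$, let $\tau=\ep^2\log\lambda$, and define $h$ and $m_\lambda$ by
\[
\widehat h(\xi)=\varphi(|\xi|)\,\frac{\K\Gamma(\tau)(\xi/|\xi|)}{\|\K\Gamma(\tau)\|_{L^2}},\qquad m_\lambda(t)=(u(t),h_\lambda(t)).
\]
By Propositions \ref{prop:res} and \ref{prop:div}, these functions $h$ lie in a bounded subset of $\Sch$. Theorem \ref{thm:dyn} and Plancherel's theorem give
\begin{equation}\label{mval}
m_\lambda(t)=\ep^2\lambda\big(\|\K\Gamma(\tau)\|_{L^2}+O(\ep)\big),\qquad\lambda^2\le t\le t_1 .
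\end{equation}

We show that \eqref{mval} holds at $t=\lambda R$ even when $\lambda R>t_1$. Cover $[t_1,\lambda R]$ by intervals $[s/2,s]$ with $s=2^{-j}\lambda R\ge t_1$. On such an interval, \eqref{fa} gives $|h_\lambda|\lesssim(\lambda^2/s)^{3/2}\jb{x/L}^{-4}$, where $L=s/\lambda\in[1,R]$ and $s\le L^2$. For small $\ep$, Lemma \ref{lem:apriori} gives $A(L)\lesssim1$. By \eqref{pair},
\[
|m_\lambda(\lambda R)-m_\lambda(t_1)|\lesssim\sum_s(\lambda^2/s)^{3/2}\frac s\lambda\lesssim\lambda^2t_1^{-1/2}\le\lambda\,\e^{-(\tau_1-\tau_0)/\ep^2}\lesssim\ep^3\lambda .
\]
In all cases, therefore, $|m_\lambda(\lambda R)|\ge\frac12\ep^2\lambda\|\K\Gamma(\tau)\|_{L^2}$ for small $\ep$.

Put $\nu=R/\lambda\ge\e^{(\tau_1-\tau_0)/\ep^2}$. By scaling and \eqref{fb},
\[
\lambda^{-3/2}\big\|\jb{x/R}^2h_\lambda(\lambda R)\big\|_{L^2}=\big\|\jb{x/\nu}^2S(\nu)h\big\|_{L^2}=\big\|\jb{2\xi}^2\widehat h\big\|_{L^2}+O(\nu^{-1}).
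\]
The main term depends only on $\varphi$. So for small $\ep$, the Cauchy--Schwarz inequality gives $|m_\lambda(\lambda R)|^2\le C\lambda^3N_R(\lambda R)$ with $C$ absolute. By \eqref{A},
\[
A(R)\ge\frac{\ep^4}{4C}\int_{\ep^{-8}}^{\e^{\tau_0/\ep^2}}\|\K\Gamma(\ep^2\log\lambda)\|_{L^2}^2\,\frac{d\lambda}\lambda=\frac{\ep^2}{4C}\,(J-o(1)).
\]
This proves \eqref{persist}.

Finally take $\rho=\sqrt{t_1}$ and $R=\rho\exp\big(2C_*/(c_1\ep^2J)\big)$. If $T_\ep>2R^4/\rho^2$, then \eqref{persist} gives $\int_\rho^RA\,d\lambda/\lambda\ge2C_*$, contradicting Proposition \ref{prop:crit}. Hence
\[
\limsup_{\ep\to0^+}\ep^2\log T_\ep\le2\tau_1+\frac{8C_*}{c_1J}\le2\tau_*+\frac{8C_*}{c_1J}.
\]
By Proposition \ref{prop:div}, $J\to\infty$ as $\tau_0\uparrow\tau_*$. The theorem follows.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{lem:duh}]
(i) By \eqref{disp}, $\|\I F(t)\|_{3,\infty}\lesssim\int_0^t(t-s)^{-1/2}\jb s^{-1}y(s)\,ds$. For $t\le1$ this is $O(y(t))$. For $t\ge1$, split the integral at $t/2$.

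(ii) and (iii). After normalization, in both cases
\begin{equation}\label{loc}
\|F(s)\|_{q',\infty}\lesssim\jb s^{-1-\theta\kappa_q}\qquad\text{for }q\in\{12/5,4\}.
\end{equation}
In case (ii) this follows by scaling, since $|x|^{-1}\jb x^{-2}\in L^{4/3}\cap L^{12/7}$. In case (iii) it holds with $\theta=1$ by H\"older's inequality, since $\frac34=\frac5{12}+\frac13$ and $\frac7{12}=\frac14+\frac13$.

We finish with a standard real interpolation argument. Fix $t$. For $j\ge0$, let $F_j$ be the restriction of $F$ to $2^j\le1+s<2^{j+1}$, and put $a_j=\jb t^{1/2}\I F_j(t)$ and $\mu_j=\jb t\,2^{-j\theta}$. From \eqref{disp} and \eqref{loc},
\[
\|a_j\|_{12/5,\infty}\lesssim\mu_j^{1/4},\qquad\|a_j\|_{4,\infty}\lesssim\mu_j^{-1/4}.
\]
Let $\alpha>0$. The sum of the $a_j$ with $\mu_j\le1/\alpha$ is $O(\alpha^{-1/4})$ in $L^{12/5,\infty}$. The sum of the others is $O(\alpha^{1/4})$ in $L^{4,\infty}$. Therefore
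\[
\Big|\Big\{x:\ \big|\textstyle\sum_ja_j(x)\big|>\alpha\Big\}\Big|\lesssim(\alpha^{-5/4})^{12/5}+(\alpha^{-3/4})^4=2\alpha^{-3},
\]
which is the required bound in $L^{3,\infty}$.
\end{proof}

\end{document}
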